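# Sharp global trace asymptotics in the self-generated magnetic field up to the stability threshold

Claude

*Autonomous unpublished manuscript*

## 1. Problem

We study the Pauli operator $H_{A,V}=((hD-A)\cdot\boldsymbol\sigma)^2-V$ in $L^2(\mathbb R^3,\mathbb C^2)$, $0<h\le1$, and the energies
$$\mathsf E(A)=\operatorname{Tr}^-H_{A,V}+\kappa^{-1}h^{-2}\|\partial A\|^2,\qquad \mathsf E^*=\inf_{A\in\dot H^1(\mathbb R^3)}\mathsf E(A).\tag{1.1}$$
Here $\operatorname{Tr}^-H=\operatorname{Tr}H^-$ with $H^-=\min(H,0)$. Let $r(x)$ be the distance to the nuclei $\mathsf x_1,\dots,\mathsf x_M$, and let $a\ge h^2$ be their minimal separation ($a=\infty$ if $M=1$). We assume
$$V=\sum_j\frac{z_j}{|x-\mathsf x_j|}+W-\eta,\qquad z_j\asymp1,\quad 0\le\eta\le C,\quad V_+\in L^{5/2},\tag{1.2}$$
$$|\partial^\alpha W|\le C(1+r)^{-1}r^{-|\alpha|},\qquad|\alpha|\le3,\tag{1.3}$$
and put $\mathsf{Weyl}_1=-\frac2{15\pi^2}h^{-3}V_+^{5/2}$.

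The *stability threshold* $\kappa_c$ is the supremum of the $\kappa$ for which $\mathsf E^*>-\infty$ when $h=1$, $V=|x|^{-1}-1$. It is positive and finite [FLL, LY, EFS1]. The Scott coefficient is
$$2S(\kappa)=\lim_{\eta\to+0}\Bigl(\mathsf E^*-\int\mathsf{Weyl}_1\,dx\Bigr),\qquad h=1,\quad V=|x|^{-1}-\eta,\tag{1.4}$$
and $S(0)=\frac18$.

For small $\kappa$, Erdős, Fournais and Solovej [EFS3] proved the two-term formula for $\mathsf E^*$ with error $o(h^{-2})$. Ivrii [I2] obtained $O(h^{-4/3})$ for $M=1$. The best bound we know of, also for small $\kappa$, is that of [I3, I4]:
$$O\bigl(h^{-1}+\kappa|\log\kappa|^{1/3}h^{-4/3}+\kappa a^{-3}h^{-2}\bigr),\qquad a\gg1.$$

We remove both $\kappa$-dependent terms, and also the smallness of $\kappa$. Theorem 4.3 states that
$$\mathsf E^*=\int\mathsf{Weyl}_1\,dx+2h^{-2}\sum_jz_j^2S(\kappa z_j)+O\bigl((1+a^{-1/2})h^{-1}\bigr)\quad\text{if }\ \kappa\max_j z_j<\kappa_c.\tag{1.5}$$
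The order $h^{-1}$ is optimal, and $\mathsf E^*=-\infty$ above the threshold. Theorem 5.1 states that $S=\frac18$ on an interval $[0,\kappa_0]$ with $0<\kappa_0<\kappa_c$, and that $S$ decreases strictly afterwards. This gives the $O(h^{-1})$ estimate asked for in Problem 5.5(i) of [I2] and answers Problem 5.4 there. It also disproves the conjecture of [EFS3] that $S$ is strictly decreasing throughout.

The use of the equation for the minimizer comes from [I1, I2]. In place of the Tauberian method we combine complex dilations [AC], a differential inequality in the manner of [Mou], the identity of [Mor], and the weights of [CT]. Commutators were applied to the semiclassical current in [F].

## 2. Estimates of the minimizer

### 2.1. Preliminary analysis

We use three known results.

**(LT)** [LLS]. For $h=1$, $\mathsf D=\boldsymbol\sigma\cdot(-i\nabla-A)$ and $\lambda>0$,
$$\operatorname{Tr}^-(\lambda\mathsf D^2-U)\ge-C\lambda^{-3/2}\int U_+^{5/2}-C\|\partial A\|^{3/2}\|U_+\|_4 .$$

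**(Loc)** [I1, Proposition 3.2 and Theorem 4.1; I3]. Let $V$ be bounded in $C^3(B(0,1))$ and let $\phi$ be a standard bump function supported in $B(0,\frac12)$. For every $\epsilon>0$,
$$\operatorname{Tr}^-(\phi H_{A,V}\phi)+\epsilon h^{-2}\int_{B(0,1)}|\partial A|^2\ge\int\mathsf{Weyl}_1\phi^2-C_\epsilon h^{-1}.$$
Moreover $\operatorname{Tr}^-(\phi H_{0,V}\phi)\le\int\mathsf{Weyl}_1\phi^2+Ch^{-1}$.

**(NM)** [I4; the case $\kappa=0$ of I3]. If $M=1$ and $V$ has compact support, then
$$\operatorname{Tr}^-H_{0,V}=\int\mathsf{Weyl}_1+\tfrac14z_1^2h^{-2}+O(h^{-1}).$$

From now on lengths are measured in units of $h^2$ and energies in units of $h^{-2}$. Then $h$ becomes $1$ and $\kappa$ is unchanged. Put $L=c\min(a,1)h^{-2}$ with $c$ small. The nuclei are at least $\max(10L,1)$ apart, $\eta\le C/L$, and for $|\alpha|\le3$
$$|\partial^\alpha(V+\eta)|\le Cr^{-1-|\alpha|},\qquad|\partial^\alpha(V-z_j/r)|\le c_0L^{-1}r^{-|\alpha|}\ \text{ in }B(\mathsf x_j,4L),\tag{2.1}$$
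where $c_0$ is small. The remainder in (1.5) becomes $O(L^{-1/2})$. We fix $\kappa_1<\kappa_c$ and assume $\kappa\max z_j\le\kappa_1$.

Write $\Pi=-i\nabla-A$ and $B=\operatorname{curl}A$, so that $\mathsf D^2=\Pi^2-\boldsymbol\sigma\cdot B$. Let $\gamma$ be the negative spectral projector of $H_{A,V}$, and set
$$\ell(x)=\min(\max(r,1),L),\qquad t(R)=\int_{\ell(x)\ge R}|\partial A|^2.$$
Fix a dyadic $L_1\in(L/400,L/200]$. Take a smooth partition $1=\psi_0+\sum_{j,\ell}\psi_{j,\ell}$, $\ell=1,2,4,\dots,L_1$. Here $\psi_{j,\ell}$ is supported where $|x-\mathsf x_j|\le2\ell$ and $\ell(x)\ge\ell/2$, and $\psi_0$ is supported in $\{r\ge L_1\}$.

The first lemma is a variant of one in [EFS2, Section 2].

**Lemma 2.1.** *Let $k\ge2$ and let $\bar A$ be the mean of $A$ over $\{|x|=R\}$. Let $A'\in H^1_0(B(0,kR))$ equal $A-\bar A$ in $B(0,R)$ and be harmonic for $R<|x|<kR$. Then*
$$\int_{|x|>R}|\partial A'|^2\le(1+Ck^{-3})\int_{R<|x|<kR}|\partial A|^2.$$

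*Proof.* Take $R=1$ and a spherical harmonic of degree $n\ge1$, and put $e=k^{-2n-1}$. Its extension vanishing at $|x|=k$ has energy $(n+1+ne)/(1-e)$. The least energy of any extension to the annulus is $(n+1)(1-e)/(1+\frac{n+1}ne)$. The ratio is $1+O(k^{-3})$. ∎

**Proposition 2.2.** (i) *If $\kappa'\max z_j<\kappa_c$, then*
$$\operatorname{Tr}^-H_{A,V}\ge\int\mathsf{Weyl}_1-C-\kappa'^{-1}\|\partial A\|^2,\qquad \mathsf E(0)\le\int\mathsf{Weyl}_1+C.$$

(ii) *A minimizer exists and satisfies $\|\partial A\|^2\le C\kappa$.*

(iii) *Let $\mathcal O(A)=\operatorname{Tr}\psi_0H^-_{A,V}-\int\mathsf{Weyl}_1\psi_0$. If $\mathsf E(A)\le\mathsf E(0)+C$, then $\mathcal O(A)\ge-\epsilon t(L_1/2)-C_\epsilon L^{-1/2}$. If $A=0$ for $r\ge L_1/2$, then $\mathcal O(A)\le CL^{-1/2}$.*

*Proof.* Cover $\{r\ge R\}$ by balls of radius $\asymp r$, with a partition $\sum\phi_n^2$. The IMS error is $O(r^{-2})$. On each ball either the potential, including this error, is negative, or (Loc) applies with semiclassical parameter $r^{-1/2}$. The total error is at most
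$$C_\epsilon R^{-1/2}+\epsilon\int_{r>R/2}|\partial A|^2.\tag{2.2}$$

(i) Take $R\asymp1/k$ with $k$ large. Lemma 2.1 replaces $A$ near the nuclei by fields $A_j$ with $\sum\|\partial A_j\|^2\le(1+\epsilon)\|\partial A\|^2$. Near $\mathsf x_j$, with $z'=z_j/(1-\epsilon)$, the localized operator is at least
$$(1-\epsilon)(\mathsf D^2-z'/r+z'^2)+(\epsilon\mathsf D^2-C1_{r<1}).$$
Apply the definition of $\kappa_c$ to the first summand and (LT) to the second. The upper bound follows from the inequality in
$$\operatorname{Tr}\gamma(\phi H\phi-|\nabla\phi|^2)=\operatorname{Tr}\phi^2H^-\le\operatorname{Tr}^-(\phi H\phi).\tag{2.3}$$

(ii) By (i), a minimizing sequence satisfies $\|\partial A_n\|^2\le C\kappa$. Its projectors $\gamma_n$ have bounded kinetic energy, so a subsequence converges locally in trace norm, while $A_n$ converges weakly in $\dot H^1$. The singularities are infinitesimally form bounded, and by (LT) the contribution of $V_+$ near infinity is uniformly small. The other terms are lower semicontinuous.

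(iii) Let $u\ge0$ be a smooth cut-off to $\{r\asymp L_1\}$. Applying (i) to $V+u/L$ gives
$$L^{-1}\operatorname{Tr}\gamma u\le\operatorname{Tr}^-H-\operatorname{Tr}^-(H-u/L)\le CL^{1/2}.\tag{2.4}$$
So the IMS error in this shell is $O(L^{-1/2})$. Now use (2.2) and (2.3). ∎

### 2.2. Resolvent estimates

Put one nucleus at the origin. For $0<\omega\le C$ and $0\le\theta\le c$ define
$$T=\omega+\frac\theta{\min(\max(|x|,1),L)},\qquad\tau=T+\ell^{-3/2},\qquad\rho^2=\omega+\ell^{-1}.$$
These functions vary on the scale $\ell(x)$, and $T\le\tau\le2\rho^2$, $\rho\le C\ell\tau$.

Let $|\partial A|\le\mu$ with $\mu\ge1$. *Constants may contain a fixed power of $\mu$.* Consider $P=\mathsf D^2-U$ with complex $U$. Near each nucleus $U$ is a multiple of $1/r$ plus a bounded function, and
$$|U|+\ell|\nabla U|\le C\rho^2,\quad|\operatorname{Im}U|\le CT\quad(r\ge\tfrac12),\qquad|\langle w,Pw\rangle|\ge c\int T|w|^2.\tag{2.5}$$
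Put $G=P^{-1}$ and $m=20$. Let $\mathcal H$ be the space with norm $\|w\|_+^2=\int T(|w|^2+\rho^{-2}|\mathsf Dw|^2)$.

A *vertex of size* $g(x)$ is an operator $X=u_0+u\cdot\Pi+\Pi\cdot u'$ with matrix coefficients satisfying $|u_0|+\rho|u|+\rho|u'|\le g$. We set
$$[X]_p=\|(\rho\tau)^{1/p}g/T\|_{L^p},\qquad p=1,2,\infty.$$
A *regular* vertex may also contain a term $\Pi u''\Pi$, supported in $\{r\ge2\}$, with $\rho^2|u''|\le g$. In a regular vertex the gradients of $u,u',u''$ obey the same bounds multiplied by $C\rho$.

**Lemma 2.3.** *Let $\mathcal W=\operatorname{Tr}(X_1G\cdots X_nG)$, $m\le n\le m+4$. Mark one vertex $X_1$, or two vertices $X_1,X_j$. Suppose the others are regular, at most one being of second order, and $|B|\le C\tau$. Then, respectively,*
$$|\mathcal W|\le C[X_1]_1\prod_{i\ne1}[X_i]_\infty,\qquad|\mathcal W|\le C[X_1]_2[X_j]_2\prod_{i\ne1,j}[X_i]_\infty.$$
*Moreover:*

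(a) *The assumptions on $B$ and on regularity are needed only within $\ell/10$ of the marked supports. A factor vanishing there may be estimated by its norm from $\mathcal H$ to $\mathcal H^*$.*

(b) *If $X_1$ has order zero, the first bound does not require first-order vertices to be regular.*

(c) *The sizes $g_i$ may be replaced by $e^{\phi_i}g_i$, where the $\phi_i$ are bounded, $\sum\phi_i=0$ and $|\nabla\phi_i|\le cT/\rho$.*

*Proof.* Test the equation $Pw=f$ against $w$ and against $T\rho^{-2}w$, using Hardy's inequality near the nuclei. This shows that $G:\mathcal H^*\to\mathcal H$ is bounded. Where $|B|\le C\rho^2$ we may replace $\mathsf D$ by $\Pi$ in the norm, so $\|X\|_{\mathcal H\to\mathcal H^*}\le C[X]_\infty$.

Normalize the unmarked vertices by $[X_i]_\infty=1$. Let $w=GX\cdots XGf$ contain at least five resolvents, with $\|f\|_{\mathcal H^*}=1$. We claim that, with $B_y=B(y,c\rho/\tau)$,
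$$|w(y)|^2+\rho^{-2}|\Pi w(y)|^2\le C\rho\tau\int_{B_y}(|w|^2+\rho^{-2}|\mathsf Dw|^2)+C\rho\le C\rho\tau/T.\tag{2.6}$$

On balls of radius $c/\rho$, interior elliptic estimates move the successive functions up the chain $H^1,H^2,W^{2,6}$. Each factor $GX$ gains one step, except that a second-order vertex only preserves the level. Hence $\|Pw\|_{L^2(B_y)}\le CT^{1/2}$, and the $L^6$ mean of $\rho^{-2}Pw$ over $B(y,c/\rho)$ is at most $C\rho^{1/2}$. It therefore suffices to bound $|w|$.

For a gradient field $v$ and $\Gamma_v=\frac12(v\cdot\Pi+\Pi\cdot v)$, we have the Morawetz identity
$$i[\Pi^2-U,\Gamma_v]=2\Pi(\partial v)\Pi-\tfrac12\Delta\operatorname{div}v+v\cdot\nabla U-\{\Pi,v\times B\}.\tag{2.7}$$
Use it with $\operatorname{Re}U$ and $v=\nabla|x-y|$, on $w$ cut off to $B_y$. The first term is nonnegative and the second is $4\pi\delta_y$. The quantities $|B|$, $|\operatorname{Im}U|$, $|\nabla U|/\rho$ and the size of the cut-off commutator are $O(\tau)$. Hardy's inequality then gives
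$$|w(y)|^2\le C\rho\tau\int_{B_y}\bigl(|w|^2+\rho^{-2}|\mathsf Dw|^2+\tau^{-2}|Pw|^2\bigr).$$
Near a singularity $z/r$ we have $\rho\asymp\tau\asymp1$. There (2.6) is elliptic regularity, since $e^{zr/2}w$ solves an equation with bounded coefficients. This proves the claim.

By (2.6), such a string followed by a vertex $X$ is Hilbert–Schmidt on $\mathcal H^*$, with norm at most $C[X]_2$. The same holds for adjoints. One of the two arcs between $X_1$ and $X_j$ contains ten resolvents. Splitting it in the middle and bounding the other arc in operator norm gives the second estimate. The first follows by splitting $g_1=g_1^{1/2}g_1^{1/2}$. The argument also proves (a).

In (b) only $|w(y)|$ is needed. Write $Pw=Xw'$ and subtract $w_1=(\Pi^2+\rho(y)^2)^{-1}\chi Xw'$, where $\chi=1$ near $B_y$. Then $\|P(w-w_1)\|_{L^2(B_y)}\le CT^{1/2}$, and the $W^{1,6}$ estimate gives $|w_1(y)|\le C\rho^{1/2}$.

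For (c), the operator $e^\phi Pe^{-\phi}-P$ is small from $\mathcal H$ to $\mathcal H^*$, and $\phi$ has bounded oscillation on $B_y$. ∎

We record a *locality principle*. Let $\theta=0$, and change $(A,U)$ linearly at distance $d$ from $\operatorname{supp}X$ in the metric $(T/\rho)|dx|$, the change of $A$ being bounded. Differentiating and using (a) and (c), we see that $\operatorname{Tr}XG(\omega G)^{m-1}$ changes by at most
$$C[X]_1\omega^{-1}e^{-cd}.\tag{2.8}$$

### 2.3. The current

**Lemma 2.4.** *At a point $y$ let $\ell\ge10$ and $q:=\rho/(\ell T)\le1$. Suppose $|B|\le\beta\le CT$ in $B(y,\ell/2)$. Let $f$ be bounded and supported in $B(y,\ell/10)$, and let $F=\{\mathsf D,\boldsymbol\sigma\cdot f\}$. Then*
$$|\operatorname{Tr}FG(\omega G)^{m-1}|\le C\rho^2\|f\|_1(\beta/T+q).\tag{2.9}$$
*Suppose also that $|\partial^\alpha U|\le C\rho^2\ell^{-|\alpha|}$ in this ball for $|\alpha|\le3$. Then the trace equals $\mathcal M+\mathcal N$, where*
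$$|\mathcal M|\le C\rho^2T^{-1}\|f\|_2\|B\|_{L^2(B(y,\ell/2))},\qquad|\mathcal N|\le C\rho^2q^2\|f\|_1.\tag{2.10}$$

*Proof.* We have $F=\sum_j\{f_j,\Pi_j\}+\boldsymbol\sigma\cdot\operatorname{curl}f$. Take $\chi$ equal to $1$ on $B(y,\ell/4)$ and supported in $B(y,\ell/3)$.

*Orbital part.* Let $v=\frac i2[P,\chi(x_j-y_j)]$, which equals $\Pi_j$ where $\chi=1$. Put
$$I_p=\operatorname{Tr}f_jG^pvG^{m-p},\qquad d_p=I_p-I_{p+1}=\operatorname{Tr}f_jG^{p+1}[P,v]G^{m-p}.$$
Since $\operatorname{Tr}f_j[\chi(x_j-y_j),G^{m-1}]=0$, we have $I_1+\dots+I_{m-1}=0$. Therefore
$$\operatorname{Tr}\{f_j,\Pi_j\}G^m=I_0+I_m=\sum_{p=0}^{m-1}\frac{m-1-2p}{m-1}\,d_p.\tag{2.11}$$
Now $[P,v]=Z+\Phi+Y$, where:

- $Z$ collects the Lorentz and Zeeman terms and has size $C\rho|B|$;
- $\Phi=-[U,v]$ is a function of size $C\rho^2/\ell$;
- $Y$ is regular, of size $C\rho^2/\ell$, and supported in $\operatorname{supp}\nabla\chi$.

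*Spin part.* The function $u=(\operatorname{curl}f)_3$ is a vertex of size $C\rho|f|$, and
$$2\operatorname{Tr}u\sigma_3G^m=\operatorname{Tr}u\sigma_3\sigma_1[\chi\sigma_1,G^m].$$
Here $[P,\chi\sigma_1]=Z'+Y'$, where $Z'$ is a function of size $C|B|$, and $Y'$ is regular, of size $C\rho/\ell$, and supported in $\operatorname{supp}\nabla\chi$. The other components are alike. Lemma 2.3 now gives (2.9).

Let $\mathcal M$ collect the terms with $Z$ or $Z'$. Its bound follows by marking two vertices. The terms with $Y$ or $Y'$ gain a factor $e^{-c/q}$ by Lemma 2.3(c).

The coefficients in (2.11) sum to zero. Summation by parts therefore turns the terms with $\Phi$ into traces $\operatorname{Tr}f_jG^{p+2}[P,\Phi]G^{m-p}$. The vertex $[P,\Phi]$ is regular of size $C\rho^3\ell^{-2}$. The one additional identity vertex costs $C/T(y)$ by Lemma 2.3(c), because the exponential weight dominates the variation of $T$ when $q\le1$. This gives the factor $q^2$. ∎

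### 2.4. Rough estimate

Suppose $H\ge-\Omega/2$. Let $\mathcal C$ run from $0$ to $i\Omega$ and then along $|\zeta|=\Omega$ to $-\Omega$. With $G=(H-\zeta)^{-1}$, the residue theorem gives
$$H^-=\frac1{\pi m}\operatorname{Im}\int_{\mathcal C}\zeta^mG^m\,d\zeta,\qquad\gamma=\frac1\pi\operatorname{Im}\int_{\mathcal C\cap\{|\zeta|\ge\beta\}}\zeta^{m-1}G^m\,d\zeta+u(H),\tag{2.12}$$
where $|u(s)|\le C(1+|s|/\beta)^{-m}$. On $\mathcal C$, condition (2.5) holds with $\omega=|\zeta|$ and $\theta=0$.

Let $\mu(y)$ be the norm of $\ell^{1/2}A(y+\ell\,\cdot)$ in $C^{1,1/4}(B(0,\frac14))$, where $\ell=\ell(y)$.

**Proposition 2.5.** *For every $\delta>0$ a minimizer satisfies $\mu(y)\le C_\delta\ell^\delta t(\ell/2)^{1/16}$.*

*Proof.* Varying $A$ with $\gamma$ fixed gives $-2\Delta A=\kappa J$, where $\int J\cdot f=\operatorname{Tr}\gamma F$. Hence, for all $s>0$,
$$|\partial A(y)|\le Cs^{-3/2}+Cs\|J\|_{L^\infty(B(y,s))}.\tag{2.13}$$

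(i) Since $\|A\|_6+\|\partial A\|\le C$, the operator $H$ is a uniformly infinitesimal perturbation of $-\Delta$. So $H\ge-C$, and $\gamma$ has bounded density. Summing local $H^2$ estimates over the eigenfunctions bounds $J$ in $L^6$ on unit balls. Thus $A$ is bounded in $C^{1,1/2}$.

(ii) Let $\ell$ be large. An eigenfunction with eigenvalue below $-C/\ell$ satisfies $\int\chi^2|w|^2\le\ell\int|\nabla\chi|^2|w|^2$ for $\chi$ supported in $B(y,\ell/2)$. By iteration, these eigenfunctions together contribute $O(\ell^{-\infty})$ to $J(y)$.

A normalized $w$ in the span of the remaining negative eigenfunctions satisfies $\|\mathsf D^2w\|_{L^2(B(y,\ell/2))}\le C/\ell$. Hence $\|\mathsf Dw\|_{L^2(B(y,1))}\le C\ell^{-1/2}$. Since $\mathsf Dw$ is bounded in $C^{1/2}$ there, $|\mathsf Dw(y)|\le C\ell^{-1/8}$. So $|J|\le C\ell^{-1/8}$, and (2.13) gives $|\partial A|\le C\ell^{-1/20}$.

(iii) Suppose $|\partial A|\le C\beta$ in $B(y,\ell/2)$, with $\ell^{-3/2+\delta}\le\beta\le C$. Put $\rho_0^2=\ell^{-1}+\beta$. We claim that
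$$|J|\le C\rho_0^2\beta\log\ell\quad\text{in }B(y,\ell/10).\tag{2.14}$$
Use (2.12). By (2.6) at $\zeta=i\beta$, the term $u(H)$ contributes $C\rho_0^2\beta$. In the integral, (2.8) lets us cut $V$ off outside $B(y,\ell/2)$ with error $O(\ell^{-\infty})$. We may then shrink $\Omega$ to $C\rho_0^2$. By (2.9) the integrand is $O(\rho_0^2\beta/\omega)$, which proves (2.14).

Choose $y$ at which $\ell^{3/2-\delta}|\partial A|$ is at least half its finite supremum, and let $\beta=|\partial A(y)|$. If the supremum is large, then $\ell$ is large by (i), and (2.14) applies. With $s=c/(\rho_0^2\log\ell)$, inequality (2.13) gives $\beta\le C(\rho_0^2\log\ell)^{3/2}$. By (ii) this forces $\beta\le C\ell^{-3/2}\log^{3/2}\ell$, so the supremum is bounded.

Now (2.14) gives $|J|\le C\ell^{-5/2+2\delta}$ for large $\ell$. The rescaled field thus has $C^{1,1/2}$ norm at most $C\ell^{2\delta}$. Its $H^1$ norm is at most $Ct(\ell/2)^{1/2}$ by the exterior Sobolev inequality. Interpolation finishes the proof. ∎

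## 3. Complex dilations

In this section $A$ is any field with
$$\|\partial A\|\le C,\qquad|A|+\ell|\partial A|\le\mu\ell^{-1/2}.\tag{3.1}$$
Let $b_\ell$ be the $L^2$ norm of $\partial A$ over $\{\ell/64\le\ell(x)\le64\ell\}$. For $\psi=\psi_{j,\ell}$ and $\mathsf x_j=0$ put
$$\Delta_\ell(A,V)=\operatorname{Tr}\psi(H_{A,V}^--H_{0,V}^-),\qquad\mathcal T_A=\operatorname{Tr}\psi G(\zeta G)^{m-1},\qquad\mathcal B_\ell=\omega|\mathcal T_A-\mathcal T_0|.$$
By (2.12), $|\Delta_\ell|\le\int_{\mathcal C}\mathcal B_\ell\,|d\zeta|$.

Write $T_\ell=\omega+\theta/\ell$ and $\nu_\ell=\ell^{3/2}T_\ell$. Then $\nu_\ell$ increases with $\ell$, $\tau_\ell=\ell^{-3/2}(1+\nu_\ell)$, and $\rho_\ell^2\le\ell^{-1}(1+\nu_\ell)$. The annulus $\{r\asymp\ell\}$ has width at least $c\nu_\ell(1+\nu_\ell)^{-1/2}$ in the metric $(T/\rho)|dx|$. So Lemma 2.3(c) gives the following rule.

**(S)** If two vertices lie in separated dyadic annuli, the larger of radius $\ell^*$, the trace gains a factor $C_n(1+\nu_{\ell^*})^{-n}$ for any $n$.

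**Proposition 3.1.** *Under (2.5), if $T_\ell\ge c\ell^{-5/4}$, then*
$$|\mathcal T_A-\mathcal T_0|\le C\rho_\ell^5T_\ell^{-4}b_\ell^2+C\ell^{-10}\|\partial A\|^2.$$

*Proof.* Transposition followed by conjugation with $\sigma_2$ shows that $\mathcal T_{sA}$ is even in $s$. So it suffices to bound its second derivative.

Split $\psi$ into cells of diameter $c\rho_\ell/T_\ell$. For each cell, subtract from $A$ its mean $\bar A$ near the cell; this is a gauge transformation. The second derivative then contains two vertices of size $C\rho|A-\bar A|$, or one of size $C|A-\bar A|^2$. Mark these. By Lemma 2.3 the cell contributes at most
$$CT_\ell^{-1}\int e^{-cd}\rho^3\tau T^{-2}|A-\bar A|^2,$$
where $d$ is the distance from the cell in the metric $(T/\rho)|dx|$.

Within Euclidean distance $\ell/4$ of the cell, Poincaré's inequality replaces $|A-\bar A|$ by $\rho T^{-1}|\partial A|$, and the sum over cells is the first term. Farther away $d\ge c(\ell+|x|)^{1/8}$, and Sobolev's inequality gives the second term. ∎

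For smaller $\omega$ we create the missing damping by a dilation. Write $V=z/|x|+W_j$ near the origin. We allow either (2.1), with $\mathsf w=1/L$, or a complex $W_j$ with $|\partial^\alpha W_j|\le Cc_0\mathsf w r^{-|\alpha|}$ and $\mathsf w=\omega\ge1/L$. For $K\ge1$ put $\theta_0=\min(K\ell^{-1/4},c)$.

**Proposition 3.2.** *For $\zeta=i\omega$ with $\omega\le\theta_0/\ell$,*
$$\begin{aligned}C^{-1}\mathcal B_\ell\le{}&\log\Bigl(2+\frac1\omega\Bigr)\Bigl(\sum_{\ell'\le L}\frac{(\ell\ell')^{1/2}b_{\ell'}}{1+\max(\ell,\ell')^{3/2}\omega}+\ell b_\ell^2\Bigr)+\omega\ell^{3/2}\theta_0^{-4}b_\ell^2\\&+K^6+K^3\mathsf w\ell^{7/4}+\ell\,\Xi(L^{3/2}\omega),\end{aligned}\tag{3.2}$$
*where $\Xi(u)=\int_u^\infty s^{-1}(1+s)^{-2}ds$, so that $\int_0^\infty\Xi=1$.*

*Proof.* Let $\Lambda=2+x\cdot\nabla$. Choose a complex $\varphi\in C_0^\infty(-1,1)$ with $\int s^n\varphi\,ds=i^n$ for $n=0,1,2$. Set
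$$W_\theta=\int\varphi(s)e^{2\theta s}W_j(e^{\theta s}x)\,ds,\qquad\psi_\theta=\sum_{n\le4}\frac{(i\theta\Lambda)^n\psi}{n!},\qquad\zeta_\theta=e^{2i\theta}\zeta.$$
By Taylor's formula, $E_0=(\partial_\theta-i\Lambda)W_\theta=O(\theta^2\mathsf w)$ and $\tilde\psi=(\partial_\theta-i\Lambda)\psi_\theta=O(\theta^4)$. With $\chi=1$ on $B(0,L/2)$ and supported in $B(0,L)$, put
$$U=\chi\bigl(e^{i\theta}z/|x|+W_\theta\bigr)+(1-\chi)(V+i\theta/L)+\zeta_\theta.$$
Then $\operatorname{Im}U\ge cT$, so (2.5) holds. The field $A$ is not deformed. Define $\mathcal T_A(\theta)$ using $U$, $\psi_\theta$ and $\zeta_\theta$.

Let $\Gamma=\Gamma_{\chi x}$, $f=\chi\,x\times B$ and $F=\{\mathsf D,\boldsymbol\sigma\cdot f\}$. Then
$$i[P,\Gamma]=\{\chi,P\}+\chi\Lambda U-F+Y,$$
where $Y$ is a second-order form supported in $\operatorname{supp}\nabla\chi$. Hence
$$\partial_\theta G=-[\Gamma,G]-i\{\chi,G\}+G\bigl(iF-iY+\partial_\theta U-i\chi\Lambda U\bigr)G.$$
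Moving the commutator onto $\psi_\theta$, we obtain
$$\partial_\theta\mathcal T_A=\zeta_\theta^{m-1}\Bigl(\operatorname{Tr}\tilde\psi G^m+\sum_{p=1}^m\operatorname{Tr}\psi_\theta G^p(iF+\chi E_0)G^{m+1-p}\Bigr)+\mathcal R.\tag{3.3}$$
Each term of $\mathcal R$ has one factor supported in $\{|x|\ge L/2\}$, of norm at most $C\rho_L^2/T_L$.

Multiply by $\omega$ and integrate over $[0,\theta_0]$, both for $A$ and for $0$. At $\theta_0$, Proposition 3.1 gives the term with $\theta_0^{-4}$. In the terms without $F$, mark $\psi_\theta$ or $\tilde\psi$. Since $[\psi_\theta]_1\le C\ell^{5/2}\tau_\ell/T_\ell$, these terms are bounded by constant multiples of
$$\theta_0^5\ell^{3/2},\qquad\theta_0^2\mathsf w\ell^{5/2},\qquad\ell(L\omega+\theta)^{-1}(1+\nu_L)^{-2}.$$
The last bound uses (S). Their integrals form the second line of (3.2).

Split $f$ into dyadic pieces $f_{\ell'}$, with $\|f_{\ell'}\|_2\le C\ell'b_{\ell'}$. Suppose first that $\ell'/\ell\notin[\frac18,8]$ or that $\nu_\ell\le C$. Marking both $\psi_\theta$ and $F$ gives
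$$C(\ell\ell')^{1/2}b_{\ell'}(\ell'\omega+\theta)^{-1}(1+\nu_{\max(\ell,\ell')})^{-1}.\tag{3.4}$$

In the remaining case, note that the sum over $p$ equals $i\partial_s\operatorname{Tr}F(P-s\psi_\theta)^{-m}$ at $s=0$. Apply Cauchy's estimate on $|s|\le cT_\ell$, and then (2.10) with $q\asymp\nu_\ell^{-1}$. The part $\mathcal N$ gives (3.4) again, and $\mathcal M$ gives $C\ell b_\ell^2(\ell\omega+\theta)^{-1}$. Integration in $\theta$ completes the proof. ∎

## 4. Several singularities

### 4.1. Decoupling of singularities

Let $\xi(R)=R^{-7/8}+L^{-1/2}$. Suppose that (3.1) holds and that $t(R)\le N\xi(R)$ for $1\le R\le L$. Then for $CK^4\le R\le L_1$,
$$\sum_{\ell\ge R/8}|\Delta_\ell|\le C\bigl(\epsilon N+N^{1/2}+K^7\bigr)\xi(R),\qquad\epsilon=K^{-2}+KR^{-1/4}\log R.\tag{4.1}$$

Indeed, the six terms of (3.2), integrated over $\omega\le\theta_0/\ell$, are bounded by constant multiples of
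$$\ell^{-1/2}\log^2\ell\,(N\xi(\ell))^{1/2},\quad\theta_0b_\ell^2\log\ell,\quad K^{-2}b_\ell^2,\quad K^7\ell^{-5/4},\quad K^4\ell^{1/2}L^{-1},\quad\ell L^{-3/2}.$$
On the rest of $\mathcal C$, use (2.8) to cut $V$ off outside $\{r\asymp\ell\}$, and shrink $\Omega$ to $C/\ell$. Proposition 3.1 bounds this part by $CK^{-2}b_\ell^2+C\ell^{-10}$. Summing over $\ell$ gives (4.1).

Similarly, with $\omega_R=R^{-3/2+1/100}$,
$$\sum_{\ell<R/8}\int_0^{\omega_R}\mathcal B_\ell\,d\omega\le C(N^{1/2}+K^7)\xi(R).\tag{4.2}$$
Here we use $b_\ell^2\le Cb_\ell$, so that the first line of (3.2) contributes at most $CR^{-1/2+1/50}\log^2R\,(N\xi(R))^{1/2}$.

Call a field *good* if it is supported in $\{r\le L_1/2\}$, satisfies (3.1) with $\mu\le C$, and has $t\le C\xi$.

**Proposition 4.1.** *A minimizer satisfies $\mu(y)\le C$ and $t(R)\le C\kappa\xi(R)$. If $L$ is large, there is a good field $A'$ with $\mathsf E(A')\le\mathsf E^*+CL^{-1/2}$.*

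*Proof.* Let $\mu=1+\sup\mu(y)$ and $N=\sup t(R)/\xi(R)$. Both are finite.

For $R\le L_1/(2k)$, apply Lemma 2.1 at each nucleus, and let $A'$ be the sum of the resulting fields. By Schauder estimates, $A'$ satisfies (3.1) with $C_k\mu$. Its tail is at most $C_kN\xi$.

In $\{r\le R\}$ the fields $A$ and $A'$ are gauge equivalent. So for $\ell<R/8$, the part $|\zeta|\ge\omega_R$ of $\Delta_\ell(A')-\Delta_\ell(A)$ is $O(R^{-10})$ by (2.8). Apply (4.1), (4.2) and Proposition 2.2(iii) to both fields:
$$0\le\mathsf E(A')-\mathsf E(A)\le\kappa^{-1}\bigl(C_0k^{-3}t(R)-t(kR)\bigr)+\bigl(\epsilon'N+C(\epsilon N+N^{1/2}+K^7)\bigr)\xi(R).\tag{4.3}$$
Here $C_0$ is absolute and $\epsilon'>0$ is arbitrary, while $C$ depends on $k$, on $\epsilon'$, and polynomially on $\mu$.

We have $\xi(R)\le k^{7/8}\xi(kR)$. First fix $k$ large and $\epsilon'$ small. Then choose $K$ and $R_0$, polynomially large in $\mu$, so that $C\epsilon$ is small for $R\ge R_0$. For radii below $kR_0$ use $t\le C\kappa$, and for radii above $L_1/2$ use the monotonicity of $t$. We obtain
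$$N\le\tfrac12N+C\kappa\mu^{n}(N^{1/2}+1).$$
Hence $N\le C\kappa\mu^{2n}$, where $n$ is fixed and $C$ no longer depends on $\mu$.

Proposition 2.5 now gives, for small $\delta$,
$$\mu(y)\le C_\delta\ell^\delta\min(1,\mu^{2n}\ell^{-1/2})^{1/16}\le C_\delta\mu^{4n\delta}.$$
Thus $\mu\le C$. The last assertion is (4.3) with $R=L_1/(2k)$. ∎

**Proposition 4.2.** *Let $A=\sum A_j$ be good, where $A_j$ is supported near $\mathsf x_j$. Then*
$$\sum_{\ell\le L_1}\bigl|\Delta_\ell(A,V)-\Delta_\ell(A_j,z_j|x-\mathsf x_j|^{-1})\bigr|\le CL^{-1/2}.$$

*Proof.* Take $K=1$. The scales $\ell\ge L^{2/3}$ are covered by (4.1), so let $\ell<L^{2/3}$.

For $\omega\le1/L$ we estimate the two integrands separately. For $\omega\ge1/L$, (2.8) lets us replace $(A,V)$ by $(A_j,z_j/|x|+\tilde\chi W_j)$, where $\tilde\chi=1$ on $B(0,2L)$ and is supported in $B(0,4L)$. For the potential $z_j/|x|+s\tilde\chi W_j$, the difference $\mathcal T_A-\mathcal T_0$ is analytic in $|s|\le2L\omega$. In this disc it obeys the bounds of Section 3 with $\mathsf w=\omega$. By the Schwarz lemma, it remains to integrate those bounds against $\min(1,(L\omega)^{-1})$.

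The last two terms of (3.2) give $C\ell^{1/2}L^{-1}+C\ell L^{-3/2}$, which sums to $O(L^{-1/2})$.

Recall that $b_{\ell'}\le C(\ell'^{-7/16}+L^{-1/4})$. The terms with $\ell'\ge L^{2/3}$ therefore give at most
$$C\ell^{1/2}\sum_{\ell'\ge L^{2/3}}\ell'^{-1}b_{\ell'}\log^2L\le CL^{-7/12}\log^2L.$$
All other terms, including those from Proposition 3.1, are at most $CL^{5/12}\log(2+1/\omega)$. After integration and summation they give $O(L^{-7/12}\log^3L)$. ∎

### 4.2. Main theorem

**Theorem 4.3.** *The limit (1.4) exists for all $\kappa<\kappa_c$. Under (1.2)–(1.3), uniformly in $a\ge h^2$ and $\kappa\max z_j\le\kappa_1<\kappa_c$,*
$$\mathsf E^*=\int\mathsf{Weyl}_1\,dx+2h^{-2}\sum_{j=1}^Mz_j^2S(\kappa z_j)+O\bigl((1+a^{-1/2})h^{-1}\bigr).$$

*Proof.* We keep the rescaled units. Bounded $L$ is covered by Proposition 2.2(i), so let $L$ be large. Put
$$\mathcal F_z(A)=\sum_{\ell\le L_1}\Delta_\ell(A,z/|x|)+\kappa^{-1}\|\partial A\|^2.$$
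By Propositions 2.2(iii) and 4.2, every good field satisfies
$$\mathsf E^*-\mathsf E(0)\le\sum_j\mathcal F_{z_j}(A_j)+CL^{-1/2}.\tag{4.4}$$
For the field of Proposition 4.1, the two sides agree up to $O(L^{-1/2})$.

The same holds, with the same $L$, for each potential $z_j/|x|-\eta$ with $0<\eta\le c_0/L$. Let $\mathcal D_j(\eta)$ be the value of $\mathsf E^*-\mathsf E(0)$ for this potential. Using the near-optimal fields of each problem as trial fields for the other, we get
$$\mathsf E^*-\mathsf E(0)=\sum_j\mathcal D_j(\eta)+O(L^{-1/2}).$$
For a single nucleus, this shows that $\mathcal D_j(\eta)$ is Cauchy as $\eta\to0$. By scaling, its limit is $2z_j^2(S(\kappa z_j)-\frac18)$.

It remains to evaluate $\mathsf E(0)$. By (2.3) and (2.4), up to $O(L^{-1/2})$ the sum $\sum_\ell\operatorname{Tr}\psi_{j,\ell}H_{0,V}^-$ depends only on $V$ in $B(\mathsf x_j,2L_1)$. Apply (NM) to $V$ cut off outside $B(\mathsf x_j,L)$, and Proposition 2.2(iii) to the outer parts. This gives $\mathsf E(0)=\int\mathsf{Weyl}_1+\frac14\sum z_j^2+O(L^{-1/2})$. ∎

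## 5. Coulomb potential

**Theorem 5.1.** *There is $\kappa_0\in(0,\kappa_c)$ such that $S=\frac18$ on $[0,\kappa_0]$ and $S$ is strictly decreasing on $[\kappa_0,\kappa_c)$.*

As a limit of infima of affine functions, $S$ is concave and nondecreasing in $\kappa^{-1}$. So it suffices to show that $S=\frac18$ near $0$ and that $S$ is not constant.

### 5.1. Small coupling

**Proposition 5.2.** *Let $V=1/|x|$ and $L=\infty$. Let $A$ have compact support and satisfy (3.1) with $\mu\le C$. If $\sum_\ell\ell^{3/2}\sup_{\ell(x)\asymp\ell}|B|$ is small enough, then*
$$\sum_\ell|\Delta_\ell(A,V)|\le C\|\partial A\|^2.$$

*Proof.* (i) We first show that $\tau$ may now be replaced by $T$ in Lemma 2.3. Define $\ell_*$ by $\nu_{\ell_*}=1$. Only the region $r\le\ell_*$ matters, and we may assume $\ell_*$ is large. The weights of Lemma 2.3(c) have bounded oscillation on $B(0,3\ell_*)$.

Take $w$ as in (2.6), and let $u$ be $w$ cut off at radius $2\ell_*$. Apply (2.7) with $U=1/r$ and $v=x(r+s)^{-1/2}$. The smallest eigenvalue of $\partial v$ is $e=(r/2+s)(r+s)^{-3/2}$. Use the equation to express $\int2e|\Pi u|^2$. The coefficient of $|u|^2$ then becomes
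$$\frac{2e}r-\frac{|v|}{r^2}+\Delta e-\tfrac12\Delta\operatorname{div}v=\frac{s+O(1)}{r(r+s)^{3/2}},$$
which is positive for $s\ge C$. Together with the local energy estimate this gives
$$N^2:=\sup_{s\ge1}s^{-1/2}\int_{r<s}\Bigl(\frac{|u|^2}r+|\Pi u|^2\Bigr)\le C\int\bigl(|(\Pi^2-r^{-1})u|+|B||u|\bigr)\bigl(|u|+\ell^{1/2}|\Pi u|\bigr).$$

By the smallness assumption, the terms containing $B$ total at most $N^2/2$. The others are at most $C\|w\|_+^2+C\int_{r<3\ell_*}|Pw|^2/T\le C$. Hence the middle expression in (2.6) is $O(\rho)$, as required.

(ii) Let $\alpha_\ell$ be the $L^2$ norm of $|\partial A|+|A|/\ell$ over the annulus defining $b_\ell$. Hardy's inequality gives $\sum\alpha_\ell^2\le C\|\partial A\|^2$.

Take $K=1$. By Proposition 3.1, the part $\omega\ge\theta_0/\ell$ of $\mathcal C$ and the endpoint $\theta=\theta_0$ contribute $C\alpha_\ell^2+C\ell^{-10}\|\partial A\|^2$ to $\Delta_\ell$. In (3.3) the terms $E_0$ and $\mathcal R$ are absent. We claim that, with $\ell^*=\max(\ell,\ell_1,\ell_2)$,
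$$\omega|\partial_\theta(\mathcal T_A-\mathcal T_0)|\le C\frac\omega{T_\ell}\sum_{\ell_1,\ell_2}\frac{(\ell_1\ell_2)^{1/4}\alpha_{\ell_1}\alpha_{\ell_2}}{(T_{\ell_1}T_{\ell_2})^{1/2}(1+\nu_{\ell^*})^2}.\tag{5.1}$$

Replace $A$ by $sA$ in the operators, keeping $f=x\times B$ fixed. The term with $\tilde\psi$ is even in $s$, and the term with $F$ vanishes at $s=0$. Differentiate the first twice and the second once. We obtain traces with two marked vertices of size $C\rho(|A|+|f|)$. Traces in which these vertices merge obey the same bound, since $T\le\rho^2$.

By (i), a marked vertex at scale $\ell_i$ costs $C\rho^{3/2}\ell_iT^{-1/2}\alpha_{\ell_i}$. This proves (5.1) for separated scales, by (S), and also when $\nu_{\ell^*}\le C$. For the term with $\tilde\psi$ at comparable scales, use $\theta^4\le C(1+\nu_\ell)^{-2}$.

There remains $F$ at scale $\ell_1\asymp\ell$, with $\nu_\ell$ large. Here we apply Cauchy's estimate and Lemma 2.4 before differentiating. The part $\mathcal M$ gives $C\omega T_\ell^{-1}\ell^{3/2}\nu_\ell^{-1}\alpha_\ell^2$. This is allowed by (5.1), because $\nu_\ell^2\le C\ell^{1/2}$. The part $\mathcal N$ vanishes at $s=0$, as both the full trace and $\mathcal M$ do. Differentiating its explicit terms produces the second marked vertex and preserves the factor $q^2\asymp\nu_\ell^{-2}$. This proves (5.1).

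(iii) Substitute $\omega=u(\ell^*)^{-3/2}$ and $\theta=v(\ell^*)^{-1/2}$. Then
$$\nu_{\ell^*}=u+v,\qquad T_{\ell_i}\ge(u+v)(\ell^*)^{-3/2},\qquad\omega/T_\ell\le(u/v)^{1/4}(\ell/\ell^*)^{1/4}.$$
The function $(u/v)^{1/4}(u+v)^{-1}(1+u+v)^{-2}$ is integrable. So the integral of (5.1), summed over $\ell$, is at most
$$C\sum_{\ell,\ell_1,\ell_2}\Bigl(\frac{\ell\ell_1\ell_2}{(\ell^*)^3}\Bigr)^{1/4}\alpha_{\ell_1}\alpha_{\ell_2}\le C\sum\alpha_\ell^2.\qquad∎$$

Now take a minimizer for $V=1/|x|-c_0/L$. By Propositions 2.5 and 4.1, $\mu(y)\le C\kappa^{1/16}\ell^{-1/64}$. For small $\kappa$, the field $A'$ of Proposition 4.1 therefore satisfies the assumptions of Proposition 5.2. Hence
$$\mathcal F_1(A')\ge(\kappa^{-1}-C)\|\partial A'\|^2\ge0,$$
and so $-CL^{-1/2}\le\mathsf E^*-\mathsf E(0)\le0$. Letting $L\to\infty$ gives $S(\kappa)=\frac18$.

### 5.2. Coupling near the threshold

The following is a many-particle version of the zero mode criterion of [FLL].

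**Proposition 5.3.** *There is $A\in\dot H^1$ such that the projector $Q$ onto $\ker\mathsf D$ is nonzero and*
$$\kappa_c^{-1}\|\partial A\|^2\le\operatorname{Tr}Qr^{-1}<\infty.$$

*Proof.* Let $\kappa_n\downarrow\kappa_c$. Choose $A_n$ with $\mathsf E(A_n)\le-n$ for $V=1/r-1$ and $\kappa=\kappa_n$. Apply Proposition 2.2(i) to $V$ and to $2V$. This shows that $\lambda_n=\|\partial A_n\|^2\to\infty$ and that the kinetic energy is $O(\lambda_n)$.

Rescale so that $\|\partial A_n\|=1$. Then
$$\operatorname{Tr}\gamma_n\mathsf D_n^2\le C/\lambda_n,\qquad\operatorname{Tr}\gamma_n(\lambda_n\mathsf D_n^2-r^{-1}+\lambda_n^{-1})\le-\kappa_n^{-1}.$$
Applying (LT) to the part $r>R$ of the potential gives
$$\operatorname{Tr}\gamma_nr^{-1}1_{r<R}\ge\kappa_n^{-1}-CR^{-1/4}-C/\lambda_n.$$
Pass to a limit $(A,\gamma)$ as in Proposition 2.2(ii). Then $\gamma\le Q$, $\|\partial A\|\le1$ and $\operatorname{Tr}\gamma r^{-1}\ge\kappa_c^{-1}$. The density of $Q$ is bounded, and it lies in $L^{4/3}$ by (LT) with $\lambda\to\infty$. So the trace is finite. ∎

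*End of the proof of Theorem 5.1.* Suppose that $S\equiv\frac18$ on $[0,\kappa_c)$.

(i) Let $A'$ and a trace class state $0\le\gamma'\le1$ be supported in $B(0,R')$, and let $zR'\le1$. Then
$$\operatorname{Tr}\gamma'(\mathsf D_{A'}^2-z/r)+z\kappa_c^{-1}\|\partial A'\|^2\ge-Cz^3R'.\tag{5.2}$$
To see this, scale to $z=1$. Add to $\gamma'$ the negative projector of $-\Delta-1/r+\eta$, cut off so that it vanishes in $B(0,R')$. Its density is bounded, so by (2.3) the cut costs at most $CR'$. Now let $\eta\to0$ in (1.4), and then $\kappa\to\kappa_c$.

(ii) Take $A$ and $Q$ from Proposition 5.3. Let $n(x)$ be the density of $Q$, and put
$$p(R)=R\int_{r>R}\frac nr,\qquad e(R)=R\int_{r>R}|\partial A|^2.$$
Use (5.2) with $A'$ from Lemma 2.1, with $z=\epsilon/(kR)$, $\epsilon\le1$, and with $\gamma'$ gauge equivalent to $\chi Q\chi$. Here $\chi$ decreases radially from $1$ at $R/2$ to $0$ at $R$. After division by $z^2$,
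$$0\le C\epsilon+Ck^2\epsilon^{-2}p(R/2)+(\kappa_c\epsilon)^{-1}\bigl(Ck^{-2}e(R)-e(kR)\bigr).\tag{5.3}$$

Next apply (LT), with $\lambda=\delta R'^2$, to $Q$ cut off to a dyadic annulus of radius $R'\ge R$. Localize the field by Poincaré's inequality. Summing with weights $R/R'$ gives
$$p(R)\le C\delta\bigl(p(R/2)+e(R/4)\bigr)+C_\delta.$$
Take $\epsilon=1$, then $k$ large and $\delta$ small, and take suprema over bounded intervals in the last two inequalities. It follows that $p$ and $e$ are bounded.

The local energy estimate and Sobolev's inequality now bound the rescaled density in $L^3$ on each dyadic annulus. So for a small fixed $\delta$, every spherical shell of relative thickness $2\delta$ has mass at most $\frac12$.

(iii) We now improve the trial state. Fix $R_1$ and put $\phi=(R_1-r)_+$ and $N(R_1)=\int_{r<R_1}n$. For $R\ge4R_1$, replace $Q$ by the projector $Q_s$ onto $e^{s\phi}\ker\mathsf D$.

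The density of $Q_s$ is at most $(1+O(s))n$. The kinetic energy of $\chi Q_s\chi$ is $\operatorname{Tr}Q_s(|\nabla\chi|^2+s^21_{r<R_1})$. With $U=\chi^2/r$,
$$\partial_s\operatorname{Tr}Q_sU\big|_{s=0}=\iint|Q(x,y)|^2(\phi(x)-\phi(y))(U(x)-U(y))\,dx\,dy\ge cN(R_1/2).$$
Indeed, the integrand is nonnegative. For $|x|<R_1/2$, the product of differences is at least $\delta^2/2$ outside the shell $\bigl||y|-|x|\bigr|\le\delta|x|$. Since $|Q(x,y)|^2\le n(x)n(y)$, this shell carries at most half of $\int|Q(x,y)|^2dy=n(x)$.

The second $s$-derivative is bounded uniformly in $R$. Choose $s=czN(R_1/2)/(2N(R_1))$ and let $R\to\infty$. Then (5.3) improves to
$$\frac{N(R_1/2)^2}{N(R_1)}\le C\Bigl(\epsilon+\frac1{k^2\epsilon}+\frac{k^2}{\epsilon^2}\limsup_{R\to\infty}p(R)\Bigr),$$
with $C$ independent of $R_1$.

By (ii), $N(R_1)\le N(R_1/2)+C$. If $\operatorname{Tr}Q=\infty$, the left side is therefore unbounded in $R_1$, which is impossible. If $\operatorname{Tr}Q<\infty$, then $p(R)\to0$, and taking $\epsilon=1/k\to0$ forces $Q=0$. This is also impossible. ∎

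### 5.3. Problems and remarks

**Remark 5.4.** (i) If some $\kappa z_j>\kappa_c$, then $\mathsf E^*=-\infty$. To see this, concentrate at $\mathsf x_j$ the field of Proposition 5.3 together with sufficiently many of its zero modes.

(ii) The order $h^{-1}$ cannot be improved in general. For $V=1/|x|-1$ and $h^{-1}$ an odd integer, the hydrogen spectrum gives
$$\mathsf E^*\le\mathsf E(0)=-\tfrac16h^{-3}+\tfrac14h^{-2}-\tfrac1{12}h^{-1}.$$
For $\kappa\le\kappa_0$, the first two terms are exactly the Weyl and Scott terms.

(iii) Unlike [I2], we keep every $z_j$ bounded below, and we assume three derivatives of $W$ everywhere rather than only near the nuclei. On the other hand, no decay beyond (1.2)–(1.3) is needed.

**Problem 5.5.** The following questions are not settled here.

(i) What happens at $\kappa\max z_j=\kappa_c$? Is $S'$ continuous at $\kappa_0$?

(ii) If the periodic trajectories have measure zero, can one extract the Schwinger term with remainder $o(h^{-1})$ for fixed $\kappa$?
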